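\documentclass[10pt,a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathrsfs}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[margin=2.54cm]{geometry}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\begin{document}

\title{Expansive automorphisms of compact K\"ahler manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f$ be an automorphism of a compact K\"ahler manifold $X$ which is expansive as a homeomorphism. We prove that $X$ has a finite \'etale cover by a complex torus, to which $f$ lifts as a hyperbolic affine map. No assumption is made on the dimension of $X$ or on the derivative of $f$.
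\end{abstract}

\maketitle

\section{Introduction}

A homeomorphism of a compact metric space is \emph{expansive} if there is $e>0$ such that any two distinct orbits are more than $e$ apart at some time. A classical problem is to describe the expansive homeomorphisms of closed manifolds. For surfaces it was solved by Hiraide \cite{Hir90} and Lewowicz \cite{Lew89}: up to conjugacy, they are Anosov maps of the torus and pseudo-Anosov maps. In higher dimensions there are further examples. Franks and Robinson \cite{FR76} constructed an expansive diffeomorphism which satisfies Axiom A but is not Anosov.

Holomorphic maps are expected to be more rigid. Ghys \cite{Ghy95} conjectured that every holomorphic Anosov diffeomorphism is an affine automorphism of a complex infra-nilmanifold, and proved this for surfaces. Recently Zhang \cite{Zha26} proved the conjecture when the stable or the unstable bundle has complex rank one, and in particular for threefolds. For projective manifolds there is the following result of Cantat.

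\begin{theorem}[{\cite[Theorem 1.4]{Can04}}]
Let $f$ be a holomorphic Anosov diffeomorphism of a projective manifold $X$. Suppose that its stable and unstable foliations are holomorphic. Then $X$ is finitely covered by a complex torus, and $f$ comes from an affine map of this torus.
\end{theorem}

The assumption on the foliations is a serious one. A priori they are only H\"older continuous, and on non-K\"ahler manifolds they need not be holomorphic \cite[Section 5]{Zha26}. We show that in the K\"ahler case a purely topological hypothesis suffices.

\begin{theorem}\label{Main}
Let $f$ be an expansive automorphism of a compact K\"ahler manifold $X$. Then there is a finite \'etale cover of $X$ by a complex torus, to which $f$ lifts as a hyperbolic affine automorphism.
\end{theorem}

Anosov diffeomorphisms are expansive, so this contains the K\"ahler case of Ghys's conjecture. It also shows that neither pseudo-Anosov maps nor the Franks--Robinson example have K\"ahler analogues.

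We first prove that $f$ is a transitive Anosov diffeomorphism (Theorem \ref{Anosov}). Next we show that the kernel of a Green current of $f$ is a continuous foliation (Theorem \ref{Foliation}) with equicontinuous holonomy (Corollary \ref{Equi}). This forces $\pi_1(X)\neq1$ (Theorem \ref{Pi}), and the structure theory of K\"ahler manifolds then gives Theorem \ref{Main}.

\section{Generalities on expansive automorphisms}

Manifolds are connected, and $n=\dim X\geqslant1$. We write $A\lesssim B$ for $A\leqslant CB$, and $A\approx B$ if also $B\lesssim A$. The positive constants $C,c$ do not depend on the number of iterations. We use freely the standard theory of hyperbolic sets \cite{Bow75,KH95} and the Bedford--Taylor calculus \cite{GZ17}.

Topological criteria for hyperbolicity of polynomial automorphisms of $\CC^2$ were given by Bedford and Dujardin \cite{BD22}. We need a criterion valid in any dimension.

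\begin{proposition}\label{AxiomA}
Let $f$ be an expansive automorphism of a compact complex manifold. Then its chain recurrent set is hyperbolic and is the closure of the set of periodic points.
\end{proposition}

\begin{proof}
Choose charts centred at all points, obtained from finitely many charts by translations. For a $\delta$-pseudo-orbit $(x_k)$ of period $N$, let $f_k$ be the map $f$ read in the charts at $x_k$ and $x_{k+1}$. Put
$$F(v)=\bigl(v_{k+1}-f_k(v_k)\bigr)_{k\in\mathbb{Z}/N},\qquad v\in(\CC^n)^N,$$
and use the maximum norm. For small $\eps$ there is $\eta>0$ such that $\|F(v)\|\geqslant\eta$ whenever $\|v\|=\eps$, for all $N$ and all small $\delta$. Otherwise we could shift the index at which the norm is attained to $0$ and pass to a limit, obtaining two distinct orbits which stay close.

Hence the restriction of $F$ to the $\eps$-polydisc is proper over the $\eta$-polydisc. Its degree is positive, because $F$ is holomorphic and $\|F(0)\|<\eta$ for small $\delta$. So $F$ has a zero. As $\eps$ is arbitrary, periodic points are dense in the chain recurrent set.

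Now let $(x_k)$ be a true orbit of period $N$, regarded as having period $mN$. The only zero of $F$ is $0$, so the degree is the multiplicity of $x_0$ as a fixed point of $f^{mN}$. By the Shub--Sullivan theorem \cite{SS74} it is bounded in $m$.

Suppose that $Df^N(x_0)$ has an eigenvalue of modulus one. Compose $f_0$ with a linear map close to the identity, so that the new return map has a primitive $m$-th root of unity as an eigenvalue, for a large prime $m$, and does not have the eigenvalue $1$. The multiplicity of $0$ for its $m$-th iterate is greater than $1$. It is congruent to $1$ modulo $m$, since the other solutions created by a perturbation form orbits of length $m$. So it exceeds $m$. By Rouch\'e's theorem the degree has not changed, which is a contradiction.

Therefore the degree is always one, and $F^{-1}$ maps the $\eta$-polydisc holomorphically to the $\eps$-polydisc. Cauchy's inequality gives $\|DF(0)^{-1}\|\leqslant\eps/\eta$ for every periodic orbit and every multiple of its period. So the operator $(v_k)\mapsto(v_{k+1}-Df(x_k)v_k)$ on bounded sequences has a uniformly bounded inverse. By Perron's criterion for exponential dichotomy, the periodic orbits are hyperbolic with uniform constants. Hence their closure is hyperbolic.
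\end{proof}

Thus $f$ satisfies Axiom A and has no cycles. In particular the union of the basins of its attractors is open and dense, and the same holds for repellers. We denote by $u(\Lambda)$ the complex dimension of the unstable bundle of a basic set $\Lambda$.

\begin{lemma}\label{Pair}
Suppose that $X$ is not a basic set. Then there are an attractor $\Lambda$, a repeller $R\neq\Lambda$ and a non-empty open set $O$ in both basins, on which the stable distribution of $\Lambda$ and the unstable distribution of $R$ intersect trivially. In particular $u(R)\leqslant u(\Lambda)$.
\end{lemma}

\begin{proof}
Take $\Lambda$ and $R$ whose basins meet. They are distinct, as otherwise $\Lambda$ would be open and closed. The two distributions are continuous, so their intersection has constant rank on some open set. If this rank is positive, Peano's theorem gives an arc tangent to both. Short subarcs then stay short under all iterates, contrary to expansivity.
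\end{proof}

From now on $(X,\omega)$ is compact K\"ahler, $f$ is expansive, and $\omega_k=(f^k)^*\omega$. Until the proof of Theorem \ref{Main} we may replace $f$ by an iterate. So we assume that $f$ has a fixed point, and that on the basic sets $f$ and $f^{-1}$ expand unstable and stable vectors, respectively, by a factor at least $2$.

\begin{lemma}\label{Count}
Let $\eps>0$ be small.
\begin{enumerate}
\item An $(m,\eps)$-separated subset of a fixed compact hyperbolic set has $\lesssim\int_X(\omega+\omega_m)^n$ points.
\item Let $\Lambda$ be an attractor of entropy $h$. Every transversal to the stable foliation of its basin contains $\gtrsim e^{hm}$ points which are $(m,\eps)$-separated. If $U$ is an unstable ball in $\Lambda$, then $f^m(U)$ has volume $\approx e^{hm}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (2) is standard \cite{Bow75}. For (1), take a point $x$ of the hyperbolic set and a ball of radius $c\eps$ about $(x,f^mx)$ in $X\times X$. Consider the component through this point of the intersection of the ball with the graph of $f^m$. By hyperbolicity and connectedness, it consists of orbits staying $\eps/3$-close to that of $x$ up to time $m$. So separated points give disjoint components. Each has volume $\gtrsim1$ by Lelong's inequality.
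\end{proof}

\section{Intersection numbers along unstable manifolds}

The next lemma is a version of the reverse Khovanskii--Teissier inequality. Its Monge--Amp\`ere argument is that of Xiao \cite{Xia15} and Popovici \cite{Pop16}. Expansion allows us to apply it to forms which are not closed.

Let $U$ be a small coordinate ball in an unstable manifold of an attractor. We use the cutoff function $\rho=\exp(-1/(1-|z|^2))$ of a smaller ball $\{|z|<1\}\Subset U$. It satisfies
\begin{equation}\label{Cutoff}
|dd^c\rho|+|d\rho|^2/\rho\lesssim\rho\,(1+|\log\rho|)^4.
\end{equation}

\begin{lemma}\label{RKT}
Let $S_k$ be smooth strongly positive forms of bidimension $(j,j)$ on $U$, where $j\geqslant1$. Suppose that $dd^cS_k$ is strongly positive (possibly zero), that $\|S_k\|_{C^2}\leqslant e^{Ck}$, and that $\int\rho S_k\wedge\omega^j\gtrsim1$. Let $\alpha\geqslant\delta\omega$, $\delta>0$, be a closed $(1,1)$-current on $X$ with H\"older local potentials. Then
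$$\liminf_{k\to\infty}\frac{\int_U\rho S_k\wedge(f^{k*}\alpha)^j}{\int_U\rho S_k\wedge\omega_k^j}\geqslant c_n\frac{\alpha^n}{\alpha^{n-j}\cdot\omega^j},$$
where $c_n>0$ depends only on $n$.
\end{lemma}

\begin{proof}
Take coordinates $(z,t)$ on $X$ with $U=\{t=0\}$. Average $\rho S_k$ smoothly over the translates $U_t$ with $|t|\leqslant e^{-Bk}$, and push the result forward by $f^k$. This gives a smooth positive form $\Xi$ on $X$ of norm $e^{O(k)}$. For $B$ large, $\int\Xi\wedge\alpha^j$ and $M=\int\Xi\wedge\omega^j$ differ by $o(1)$ from the two integrals in the statement. Moreover $\omega\lesssim4^{-k}\omega_k$ on each $U_t$.

By Yau's theorem \cite{Yau78} there is a K\"ahler form $\beta=\alpha+dd^c\varphi$ with $\sup\varphi=0$ and
$$\beta^n=\frac{\alpha^n}{2}\Bigl(\frac{\Xi\wedge\omega^j}{M}+\frac{\omega^n}{\int\omega^n}\Bigr).$$
Ko{\l}odziej's estimate (\cite{Kol98}, \cite[Chapter 12]{GZ17}) bounds $\|\varphi\|_\infty$ by a constant times the $n$-th root of the $L^s$-norm of the density, for any $s>1$. The density has fixed mass and is $e^{O(k)}$. Taking $s$ close to $1$, we get $\|\varphi\|_\infty=o(2^k)$.

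Diagonalizing $\omega$ with respect to $\beta$ gives $\omega^j\leqslant\binom nj\frac{\beta^{n-j}\wedge\omega^j}{\beta^n}\beta^j$. By the Cauchy--Schwarz inequality,
$$\binom nj\Bigl(\int\Xi\wedge\beta^j\Bigr)(\alpha^{n-j}\cdot\omega^j)\geqslant\Bigl(\int\sqrt{\beta^n\cdot(\Xi\wedge\omega^j)}\Bigr)^2\geqslant\frac{\alpha^nM}{2}.$$

It remains to replace $\beta$ by $\alpha$, one factor at a time. On $U_t$ put $a=f^{k*}\alpha$, $b=f^{k*}\beta$, $\Phi=\varphi\circ f^k$ and $\Psi=2^k(e^{\Phi/2^k}-1)\leqslant0$. Let $R$ be the product of $S_k$ with $j-1$ factors equal to $a$ or $b$. Since $dd^cR\geqslant0$, we have $\int dd^c(\rho\Psi)\wedge R\leqslant0$. Also
$$dd^c\Psi=e^{\Phi/2^k}(b-a+2^{-k}d\Phi\wedge d^c\Phi).$$
We absorb the mixed terms of $dd^c(\rho\Psi)$ into the gradient term and use \eqref{Cutoff}. This gives
$$\int\rho\,e^{\Phi/2^k}(b-a)\wedge R\lesssim2^k\int\rho(1+|\log\rho|)^4\,\omega\wedge R\lesssim k^42^{-k}\int\rho\,a\wedge R+e^{-k}.$$
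In the last step we discarded the set $\{\rho\leqslant e^{-B'k}\}$ with $B'$ large, which is allowed because $R$ has mass $e^{O(k)}$. As $e^{\Phi/2^k}\to1$ uniformly, we obtain $\int\Xi\wedge\beta^j\leqslant(1+o(1))\int\Xi\wedge\alpha^j+o(1)$.
\end{proof}

Put $D_i(m)=\int_X\omega_m^i\wedge\omega^{n-i}$. By the Khovanskii--Teissier inequalities this sequence is log-concave in $i$.

\begin{theorem}\label{Anosov}
The map $f$ is a transitive Anosov diffeomorphism. If its entropy is $\log d$, then $D_i(m)\lesssim d^m$ for all $i$.
\end{theorem}

\begin{proof}
Take $\Lambda$ and $R$ from Lemma \ref{Pair}, or $\Lambda=R=X$ if $X$ is a basic set. Put $p=u(\Lambda)$ and $q=n-p$. Then $1\leqslant u(R)\leqslant p\leqslant n-1$.

\emph{Step 1: $u(R)=p$.} Apply Lemma \ref{RKT} with $S_k=1$ and $\alpha=\omega_{-m}+\delta\omega$, where $\delta=4^{-m}$. On $U$ we have $f^{k*}\alpha\leqslant2\delta\omega_k$. Hence
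$$\delta^{p-1}D_{p-1}(m)\lesssim\alpha^n\lesssim\delta^p\,\alpha^q\cdot\omega^p\lesssim\max_{i\geqslant p}\delta^iD_i(m).$$
By log-concavity $D_p/D_{p-1}\gtrsim4^m$. The same argument for $f^{-1}$ gives $D_{u(R)+1}/D_{u(R)}\lesssim4^{-m}$. Using log-concavity again, we get $u(R)=p$. Writing $D=D_p$, we also get
\begin{equation}\label{Gap}
D_i(m)\lesssim4^{-m}D(m)\qquad(i\neq p).
\end{equation}

\emph{Step 2: $D(m)\approx d^m$ for some $d$.} Let $P_{ij}=\omega_{m+1}^i\cdot\omega_m^{p-i}\cdot\omega_{-1}^j\cdot\omega^{q-j}$, so that $P_{ij}\approx D(m)$. For $i<p$ and $j<q$ consider the bilinear form
$$(x,y)\mapsto x\cdot y\cdot\omega_{m+1}^i\cdot\omega_m^{p-1-i}\cdot\omega_{-1}^j\cdot\omega^{q-1-j}$$
on $H^{1,1}(X,\RR)$. It has exactly one positive eigenvalue, by the mixed Hodge index theorem \cite{DN06}. By \eqref{Gap}, its Gram matrix on $\omega_m,\omega_{m+1},\omega,\omega_{-1}$ has diagonal $2\times2$ blocks of size $O(4^{-m}D(m))$. So the second singular value of the off-diagonal block obeys the same bound. This means that
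$$P_{ij}P_{i+1,j+1}=P_{i+1,j}P_{i,j+1}(1+O(4^{-m})).$$
Multiplying over $i,j$ gives $D(m)D(m+2)=D(m+1)^2(1+O(4^{-m}))$, and the claim follows.

\emph{Step 3: $\Lambda$ and $R$ have entropy $\log d$.} Apply Lemma \ref{RKT} with $S_k=1$ and $\alpha=\omega_m+\omega_{-l}$, where $l\gg m$. Here $\alpha^n\geqslant D(m+l)$, and $\alpha^q\cdot\omega^p\leqslant2D(l)$ by \eqref{Gap}. So $v(k)=\int_U\rho\,\omega_k^p$ satisfies $v(k+m)\geqslant c\,d^mv(k)$ for large $k$, with $c$ independent of $m$. By Lemma \ref{Count} the entropy of $\Lambda$ equals $\log d$. The case of $R$ is symmetric.

\emph{Step 4: $\Lambda=X$.} Suppose not. The two foliations on $O$ are now transverse. Choose small product neighbourhoods $O''\Subset O'\Subset O$, with $O'$ disjoint from all its iterates. The closure of the orbit of $O'$ is a hyperbolic set.

Let $0\leqslant a\leqslant m$. By Lemma \ref{Count}(2) and the product structure, $O''$ contains $\gtrsim d^ad^{m-a}$ points separated during the time interval $[-a,m-a]$. Apply $f^{-a}$ to them. Points obtained from different values of $a$ are also separated, since each orbit visits $O'$ only once. So we have $\gtrsim md^m$ separated points. This contradicts Lemma \ref{Count}(1).
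\end{proof}

In particular, all stable and unstable leaves are dense. We keep the notation $p,q,d$. Unless stated otherwise, a \emph{leaf} is an unstable leaf.

\section{The Green current and the stable holonomy}

The following construction is due to Dinh and Sibony \cite{DS05}.

\begin{proposition}\label{Green}
Let $\mu$ be the spectral radius of $f^*$ on $H^{1,1}(X,\RR)$. The forms $\omega_k$ have local potentials of size $O(k^C\mu^k)$. There is a closed positive $(1,1)$-current $T$ with H\"older potentials such that $f^*T=\mu T$ and $T$ is non-zero on some leaf.
\end{proposition}

\begin{proof}
We have $\mu>1$, since $D_1(k)\gtrsim4^k$. Let $\theta$ be a column of smooth forms representing a basis of $H^{1,1}$, and write $f^*\theta=A\theta+dd^c\varphi$. Then
$$f^{k*}\theta=A^k\theta+dd^c\sum_{j<k}A^{k-1-j}\varphi\circ f^j.$$
Let $\|A^k\|\approx k^e\mu^k$. The forms $\omega_k/(k^e\mu^k)$ have mass $\approx1$, and their potentials are bounded in a H\"older norm of small exponent. Take for $T$ a limit of their Ces\`aro means.

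If $u$ is a local potential of $T$, then so is $\mu^{-k}u\circ f^k$. Hence $T$ vanishes on stable leaves. If it also vanished on all unstable leaves, it would be smooth by Journ\'e's lemma \cite{Jou88}, and then zero by positivity.
\end{proof}

The stable holonomy is not known to be holomorphic, but it is almost holomorphic at small dynamical scales. We make this precise.

\begin{definition}
A \emph{scaled domain} is an open set $Y\subset\CC^s$ with a closed positive $(1,1)$-current $T$ and continuous Hermitian metrics $\gamma_k$. We require the following for large $k$, uniformly on compact subsets. Here $\beta$ is the Euclidean form.
\begin{itemize}
\item Every point is the centre of a holomorphically embedded unit ball, called a \emph{$k$-chart}, in which $\gamma_k$ is comparable to the standard metric and $\mu^kT$ has a potential of bounded H\"older norm.
\item We have $\gamma_k\gtrsim4^k\beta$ and $\int\beta^{s-i}\wedge\gamma_k^i\lesssim k^C\mu^{ik}$.
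\end{itemize}
Let $H$ be a homeomorphism between open subsets of scaled domains $Y$ and $Y'$. It is \emph{admissible} if the following holds uniformly for $y$ in compact subsets. In the $k$-charts at $y$ and $H(y)$, on a ball of fixed radius, $H$ is $O(e^{-ck})$-close to a uniformly bi-Lipschitz holomorphic map $\iota$, and $\mu^k(\iota^*T'-T)$ has a potential of size $O(e^{-ck})$.
\end{definition}

Compositions of admissible maps are admissible.

\begin{example}\label{Stable}
A coordinate ball in a leaf is a scaled domain with $\gamma_k=\omega_k$. Its $k$-charts are the images under $f^{-k}$ of unstable balls of a fixed small radius. The integral bound is the Chern--Levine--Nirenberg inequality.

Every stable holonomy $h$ is admissible. Indeed, the local leaves through $f^k(y)$ and $f^k(h(y))$ are holomorphic graphs at distance $O(2^{-k})$. We take for $\iota$ the projection from one graph to the other.
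\end{example}

\begin{lemma}\label{Invariance}
Let $H\colon O\to O'$ be admissible.
\begin{enumerate}
\item If $T'^j=0$ on $O'$, then $T^j=0$ on $O$. If $\varphi$ is smooth and $\varphi T'^j$ is closed, then $(\varphi\circ H)T^j$ is closed. Moreover $H^*(T'^s)=T^s$ as measures.
\item Suppose that $T^s$ has full support. Let $A$ and $B$ be differences of continuous plurisubharmonic functions on $O$ and $O'$, such that
$$dd^cA\wedge T^{s-1}+H^*(dd^cB\wedge T'^{s-1})\geqslant T^s.$$
Then the set $\{A+B\circ H>0\}$ is either empty or not relatively compact in $O$.
\end{enumerate}
\end{lemma}

\begin{proof}
Cover a given compact set by halves of $k$-charts $Q$, with bounded overlap and a uniformly smooth partition of unity. Glue the maps $\iota$ by the Riemannian centre of mass, for a smooth metric of bounded geometry comparable to $\gamma'_k$. We get smooth maps $H_k$ which are $O(e^{-ck})$-close to each $\iota$ in the $C^3$-norm of the charts. They converge uniformly to $H$. Being orientation-preserving local diffeomorphisms of degree one, they are injective on compact subsets.

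Integration by parts shows that, in each chart, $H_k^*T'^j-T^j$ has norm $O(e^{-ck}\mu^{-jk})$ as a functional on $C^2$ forms, with a smaller $c$. Put $a_i(Q)^2=\int_Q\beta^i\wedge\gamma_k^{s-i}$. By Cauchy's estimates, a fixed smooth form of bidegree $(i,l)$ has $C^2$-norm $\lesssim a_i(Q)a_l(Q)$ on half of $Q$. By assumption,
\begin{equation}\label{Sum}
\sum_Qa_i(Q)^2\lesssim k^C\mu^{(s-i)k}.
\end{equation}

(1) Pair $(\varphi\circ H_k)(H_k^*T'^j-T^j)$ with a test form. By \eqref{Sum} and the Cauchy--Schwarz inequality, the result is $O(k^Ce^{-ck})$. Thus $H_k^*(\varphi T'^j)\to(\varphi\circ H)T^j$, which gives all three assertions.

(2) Put $w=A+B\circ H$. Let $\chi\geqslant0$ be smooth and non-decreasing, and vanish on $(-\infty,t]$ for some $t>0$. It suffices to show that if $\{w>0\}\Subset O$, then
$$I=\int\chi(w)\bigl(dd^cA\wedge T^{s-1}+H^*(dd^cB\wedge T'^{s-1})\bigr)\leqslant0.$$
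By regularization we may assume that $A$ and $B$ are smooth. With $w_k=A+B\circ H_k$ we have
$$I=-\lim\int d\chi(w_k)\wedge\bigl(d^cA\wedge T^{s-1}+H_k^*(d^cB\wedge T'^{s-1})\bigr).$$
Replace the last term by $d^c(B\circ H_k)\wedge T^{s-1}$. The error is
$$\lesssim e^{-ck}\mu^{-(s-1)k}\Bigl(\sum_Qa_1(Q)^2+\sum_{Q'}a_1(Q')^2\Bigr),$$
where $Q'$ runs over the corresponding charts of $Y'$. This tends to zero by \eqref{Sum}. Hence
$$I=-\lim\int\chi'(w_k)\,dw_k\wedge d^cw_k\wedge T^{s-1}\leqslant0.\qedhere$$
\end{proof}

Let $\nu\geqslant1$ be the largest integer such that $T^\nu$ is non-zero on some leaf, and put $r=p-\nu$.

\begin{corollary}\label{Support}
The current $T^\nu$ has mass $\gtrsim1$ on every ball of a given radius in every leaf.
\end{corollary}

\begin{proof}
Stable leaves are dense. So if $T^\nu$ vanished on one ball, it would vanish on all leaves by Lemma \ref{Invariance}(1). Uniformity follows from the continuity of the potentials and the compactness of $X$.
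\end{proof}

\section{The kernel of the Green current}

\begin{definition}
A \emph{patch} is an open subset of a leaf with a biholomorphism onto a product of balls $V\times Y\subset\CC^r\times\CC^\nu$, such that $T=g^*T_0$ for the projection $g$ to $Y$ and a current $T_0$ on $Y$.
\end{definition}

If $r=0$, every coordinate ball is a patch. In the proofs of this section we assume $r\geqslant1$. We use Demailly's approximation by Bergman kernels \cite{Dem92}.

\begin{proposition}\label{Patch}
There exists a patch.
\end{proposition}

\begin{proof}
Call a holomorphic $1$-form $a$ on an open subset of a leaf \emph{null} if $ia\wedge\bar a\wedge T^\nu=0$. Let $e\geqslant0$ be maximal such that some ball $U$ in a leaf has a holomorphic submersion $g\colon U\to\CC^e$ with all $dg_i$ null. Then $e\leqslant\nu$. Write $T=dd^cu$ on $U$. Note that if $u$ is pluriharmonic on the fibres of a submersion, then $T$ is locally a pullback, being closed and positive.

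If $e=\nu$, then $T^\nu$ is an integral of fibres of $g$ with respect to a measure of full support. Since $T^{\nu+1}=0$, the function $u$ is pluriharmonic on all fibres, and we obtain a patch. So suppose that $e<\nu$.

\emph{Step 1: almost null forms.} Let $N$ be $k^2\mu^k$ or $\sqrt2k^2\mu^k$. Let $K$ be the Bergman kernel, on the diagonal, of $U$ with weight $e^{-Nu}$. The Ohsawa--Takegoshi theorem and the mean value inequality give $|\log K-Nu|\lesssim k$ on compact sets, because $u$ is H\"older. Let $s$ be a Gaussian random combination of an orthonormal basis, and put $\psi=\log|s|^2-Nu$. At every point the expectation of $|\psi|$ is $O(k)$.

The function $\chi(t)=t+\sqrt{1+t^2}$ is convex and increasing, and $dd^c\psi\wedge T^\nu\geqslant0$. Therefore
$$\int_{s\neq0}\rho\,\chi''(\psi)\,d\psi\wedge d^c\psi\wedge T^\nu\wedge\omega_k^{r-1}\leqslant\int\chi(\psi)\,dd^c\rho\wedge T^\nu\wedge\omega_k^{r-1}.$$
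We have $\pm dd^c\rho\lesssim4^{-k}\omega_k$, and the support of $\rho$ is covered by $\approx d^k$ $k$-charts. So the right side has expectation $O(k4^{-k}\mu^{-\nu k}d^k)$. Likewise $\int\rho|\psi|\omega_k^p$ has expectation $O(kd^k)$.

Let $\varpi=dg_1\wedge\dots\wedge dg_e$. The function $\lambda=\log|\varpi|^2_{\omega_k}$ is $O(k)$ and satisfies $dd^c\lambda\geqslant-C\omega_k$. Integration by parts gives $\int\rho(dd^c\lambda+C\omega_k)\wedge\omega_k^{p-1}\lesssim d^k$.

By averaging we find functions $s,s'$, one for each value of $N$, and a $k$-chart $Q$ on which all these integrals are at most a constant times their average over the charts. We identify $Q$ with its image under $f^k$, and let $u$ now be a bounded potential of $T$ there. Put $M=k^2$. After multiplying $s,s'$ by units, we have $\psi=\log|s|^2-Mu$ and $\psi'=\log|s'|^2-\sqrt2Mu$. Then
\begin{equation}\label{Good}
\|\psi\|_{L^1(Q)}\lesssim k,\qquad\int_Q\chi''(\psi)\,d\psi\wedge d^c\psi\wedge T^\nu\wedge\omega^{r-1}\lesssim k4^{-k},
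\end{equation}
and the same holds for $\psi'$. Moreover $dd^c\log|\varpi|^2$ has bounded mass on a smaller ball. We consider the closed meromorphic form
$$a=\frac{ds}{Ms}-\frac{ds'}{\sqrt2Ms'}=\frac{\partial\psi}{M}-\frac{\partial\psi'}{\sqrt2M}.$$

\emph{Step 2: independence of $a$ from $\varpi$.} Pass to a subsequence along which the balls $Q$ and the potentials $u$ converge. By the mass bound, $\varpi$ converges to a non-zero form after multiplication by units. So on a smaller ball of fixed size there are converging coordinates $z$ in which $\varpi$ is proportional to $dz_1\wedge\dots\wedge dz_e$.

Since $e<\nu$, Corollary \ref{Support} shows that the limit of $u$ is not pluriharmonic on all fibres of $(z_1,\dots,z_e)$. We may assume that it is not harmonic in the direction $z_p$. Then there is an open family of discs in this direction for which the boundary mean of $u$ exceeds its value at the centre by at least $c$.

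For most of these discs the following hold. First, by \eqref{Good} and Jensen's formula, the numbers $l,l'$ of zeros of $s,s'$ in the disc satisfy $1\leqslant l\lesssim M$ and $l'\lesssim M$. Second, the boundary circle is at distance at least $M^{-2}$ from the divisor of $ss'$. Indeed, this divisor has volume $O(M)$, so its $2M^{-2}$-neighbourhood has volume $O(M^{-3})$, and the proportion of bad circles is $O(M^{-1})$. On a good circle
$$\Bigl|\oint a\Bigr|=\frac{2\pi}{M}\Bigl|l-\frac{l'}{\sqrt2}\Bigr|\gtrsim M^{-2}.$$
Thus $\varpi'=dz_1\wedge\dots\wedge dz_e\wedge a$ has norm $\gtrsim M^{-2}$ at some point $x$ of the circle.

Let $Q'$ be the ball of radius $M^{-2}/2$ about $x$. The functions $\log|s|$ and $\log|s'|$ are pluriharmonic on the doubled ball. So $\psi$, $\psi'$ and $a$ are $O(k^C)$ on $Q'$, and \eqref{Good} gives
\begin{equation}\label{Almost}
\int_{Q'}ia\wedge\bar a\wedge T^\nu\wedge\omega^{r-1}\lesssim k^C4^{-k}.
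\end{equation}

\emph{Step 3: passage to the limit.} Choose $j_0\approx\log k$ such that the $j_0$-chart at $x$ lies in $Q'$. For $j_0\leqslant j\leqslant2j_0$, the supremum $n_j$ of $|\varpi'|$ in the $j$-chart at $x$ lies between $k^{-C}$ and $k^C$. So $n_j\lesssim n_{j+1}$ for some such $j$. The $(j+1)$-chart lies in a fixed compact part of the $j$-chart. Hence the forms $\varpi'/n_j$, read in the $j$-charts, subconverge to a non-zero closed decomposable $(e+1)$-form on a ball in some leaf.

The contractions of $\varpi'/n_j$ with constant $e$-vectors are combinations of $a$ and the null forms $dz_1,\dots,dz_e$. The rescaling changes \eqref{Almost} only by a power of $k$. So the contractions of the limit form are null. Near a point where this form does not vanish, it defines a submersion to $\CC^{e+1}$ with null differentials. This contradicts the choice of $e$.
\end{proof}

\begin{theorem}\label{Foliation}
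Every point of every leaf lies in a patch, and the submersions $g$ can be chosen to depend continuously on the local leaf. Their fibres form a continuous foliation $F$ of $X$, invariant under $f$ and under stable holonomies.
\end{theorem}

\begin{proof}
\emph{Step 1: the topological foliation.} Let $h$ be a stable holonomy between open subsets of two patches. By Lemma \ref{Invariance}(1), the currents $(g'_i\circ h)T^\nu$ are closed. So $g'\circ h$ is locally constant on the fibres of $g$.

Fix a patch $U_0$. A neighbourhood of any point of $X$ projects into $U_0$ along stable leaves. Pulling back the fibres of $g$ to the local unstable leaves, we get a well-defined continuous foliation $F$ of real dimension $2r$. It agrees with the given fibration on every patch. Since $f(U_0)$ is a patch, $F$ is $f$-invariant.

Induction on $k$ gives the following property.
\begin{itemize}
\item[$(*)$] If two points lie on one plaque of $F$ and their first $k$ iterates stay sufficiently close in the leaves, then their $k$-th iterates lie on one plaque.
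\end{itemize}

\emph{Step 2: a volume bound.} We claim that the fibres of the patches $f^k(U_0)$ have uniformly bounded volume in unit balls centred at the images of a compact subset of $U_0$.

Let $\mathscr C$ be the sheaf on $X$ of continuous functions locally constant along $F$. Tensoring the smooth de Rham complex with $\mathscr C$ over $\RR$ gives a fine resolution of $\mathscr C$. Let $O$ be open in a foliation chart, with projection $\pi$ to the transversal. The sheaves $R^j\pi_!(\mathscr C|_O)$ are modules over the continuous functions, so they are soft, and they vanish for $j>2r$. Thus $H^j_c(O,\mathscr C)=0$ for $j>2r$. For a whole chart, $H^{2r}_c$ is the space of compactly supported continuous functions on the transversal.

By the Mayer--Vietoris sequence, $H^{2r}(X,\mathscr C)$ is generated by classes supported in finitely many charts. So in our resolution
$$\omega^r=\sum_a\Theta_a+d\xi,$$
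where each $\Theta_a$ is closed, is supported in a chart, and has bounded integrals over its smooth plaques. The restrictions of $\Theta_a$ and $\xi$ to smooth plaques are uniformly bounded forms.

Let $P$ be a fibre of $f^k(U_0)$, let $x$ be the given centre, and let $\tau$ be the distance to $x$ in the leaf. Multiply the last identity by $(e^{-\eps\tau}-e^{-\eps c2^k})_+$ and integrate over $P$. For $I=\int_Pe^{-\eps\tau}\omega^r$ we get
$$I\leqslant C\eps I+C\sum e^{-\eps\tau}+o(1),$$
where the sum is over the plaques in $P$. Here we used that $P$ has volume $e^{O(k)}$. By $(*)$, boundedly many of these plaques meet any unit ball. Leaves have polynomial volume growth, so the sum is bounded. Taking $\eps$ small proves the claim.

\emph{Step 3: regularity.} Let $x\in X$. Since leaves are dense, the local leaf through $x$ is a limit of local leaves $W_i$ contained in such patches $f^k(U_0)$. By Step 2 and Bishop's theorem \cite{Bis64}, the plaque $P$ of $F$ through $x$ is analytic.

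Choose a small complex $\nu$-disc $\Delta$ transverse to $P$ at a smooth point, and discs $\Delta_i\subset W_i$ converging to $\Delta$. The plaques of $W_i$ near $P$ have intersection number one with $\Delta_i$. They are complex, so they meet $\Delta_i$ once and transversally. This defines holomorphic projections to $\Delta_i$. By Montel's theorem they subconverge to a holomorphic map $g$ which sends each point near $x$ to a point of $\Delta$ on its plaque. So the fibres of $g$ are the plaques, and $g$ is a topological submersion.

For every non-zero linear form $\ell$, the Milnor fibre of $\ell\circ g$ at $x$ is therefore acyclic. By A'Campo's theorem \cite{AC73} the monodromy of a critical point has Lefschetz number zero, so $x$ is not critical for $\ell\circ g$. Thus $g$ is a submersion. The potential of $T$ is pluriharmonic on its fibres by continuity, so we have a patch. Now that all leaves are covered by patches, projection to translates of $\Delta$ gives submersions depending continuously on the local leaf.
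\end{proof}

\section{Equicontinuity of the transverse holonomy}

We first show that the transverse current $T_0$ is non-degenerate at every point.

\begin{lemma}\label{Bump}
Let $V\times Y$ be a patch, $T_0=dd^cu$, and let $B\Subset Y$ be a ball. Let $y\in B$, $\chi\in C(\overline B)$ and $\eps>0$. Then there are $M\geqslant0$ and a smooth plurisubharmonic function $v$ near $\overline B$ such that $\psi=v-Mu$ satisfies $\psi\leqslant\chi$ and $\psi(y)>\chi(y)-\eps$. In particular, $T_0$ does not vanish on any non-constant holomorphic disc.
\end{lemma}

\begin{proof}
Suppose that the first assertion fails. By the Hahn--Banach theorem there is a probability measure $\sigma\neq\delta_y$ on $\overline B$ such that $v(y)\leqslant\int v\,d\sigma$ for all $v$, and $\int u\,d\sigma=u(y)$. By duality again, $\sigma-\delta_y=dd^cS$ for a positive current $S$ of bidimension $(1,1)$ with compact support, as observed by Duval and Sibony \cite{DS95}. There is a ball not containing $y$ on which $S\neq0$ and $dd^cS\geqslant0$.

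Mollify $S$ at the scale $e^{-Ak}$ and pull it back by $g$. Over this ball we get forms $S_k$ of bidimension $(r+1,r+1)$ as in Lemma \ref{RKT}. They satisfy $S_k\wedge T^2=0$. If $\tau$ is the H\"older exponent of $u$, then $S_k\wedge T$ has mass $O(e^{-A\tau k})$.

Take $\alpha=T+\delta\omega+\omega_{-l}$ with $l$ large and $4^{-l}\leqslant\delta$. For large $A$, the left side in Lemma \ref{RKT} is at most $(2\delta)^{r+1}$. By Theorem \ref{Anosov} we have $\alpha^{n-r-1}\cdot\omega^{r+1}\lesssim d^l$. On the other hand,
$$\alpha^n\geqslant\delta^r\int_Xf^{l*}(T^\nu\wedge\omega^r)\wedge\omega^q\gtrsim\delta^rd^l.$$
To see the last inequality, slice by parallel translates $U_t$ of an unstable ball. By Lemma \ref{Count}(2), each $f^l(U_t)$ contains $\gtrsim d^l$ disjoint balls of fixed radius. They are uniformly close to unstable balls, so Corollary \ref{Support} applies to them by continuity.

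We conclude that $\delta^{r+1}\gtrsim\delta^r$, which is false for small $\delta$. The last assertion follows from the maximum principle, on taking $\chi(z)=-|z-y|^2$.
\end{proof}

The foliation $F$ and the stable foliation span a continuous foliation $\mathscr F$ of $X$ of real codimension $2\nu$. We fix a finite atlas for $\mathscr F$ whose transversals $Y_a$ are bases of patches, such that slightly smaller charts still cover $X$.

\begin{lemma}\label{Scaled}
The transversals $(Y_a,T_0)$ are scaled domains, for metrics satisfying $\gamma_k\approx\gamma_{k+1}$. The transition maps are admissible.
\end{lemma}

\begin{proof}
For $x\in V\times Y$ and $w\in T_{g(x)}Y$, let $|w|_{k,x}$ be the least $\omega_k$-norm of a lift of $w$ at $x$. We claim that on compact subsets
\begin{equation}\label{Parallel}
|w|_{k,x}\approx|w|_{k,x'}\qquad\text{whenever }g(x)=g(x').
\end{equation}
The proof is a rescaling argument of Brody--Zalcman type. Suppose that the claim fails. Projecting small discs from the $k$-charts at $x'$, we get holomorphic discs $\varphi_k$ in $Y$ such that $\mu^k\varphi_k^*T_0$ has a potential tending to zero, while $|\varphi_k'(0)|_{k,x}\to\infty$.

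Consider $s(t,z)=|\varphi_k'(t)|_{k,z}$ on pairs with $g(z)=\varphi_k(t)$. Start at $(0,x)$. Whenever possible, move to a pair at which $s$ is twice as large, changing $t$ by at most $1/s$ and $z$ by $\omega_k$-distance at most $1$. Since $s=e^{O(k)}$, this stops after $O(k)$ steps. In total $t$ has moved by $o(1)$, and $z$ by Euclidean distance $O(k2^{-k})$.

At the final pair $(t,z)$, rescale $\varphi_k$ by $1/s$ and read it in the transversal of the patch at $f^k(z)$. On a disc of fixed radius the derivative is bounded, and at the centre it is $\approx1$. A limit is a non-constant disc on which the transverse current vanishes. This contradicts Lemma \ref{Bump} and proves \eqref{Parallel}.

Let $\gamma_k$ be the norm $|\cdot|_{k,x}$ along $\{0\}\times Y$. Then $4^k\beta\lesssim\gamma_k\leqslant\omega_k|_{\{0\}\times Y}$, which gives the required bounds. For $k$-charts we take the images under $g\circ f^{-k}$ of transversals of fixed size at the points $f^k(x)$. They are embedded by $(*)$, and uniformly bi-Lipschitz by \eqref{Parallel}. Admissibility now follows from Example \ref{Stable} and Theorem \ref{Foliation}.
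\end{proof}

The next statement plays the role of Koebe's distortion theorem. Its proof adapts the Aleksandrov maximum principle and the growth lemma of Landis. We write $B_k(y,t)$ for a ball of the metric $\gamma_k$.

\begin{proposition}\label{Koebe}
Let $H$ be a composition of transition maps which is defined on $B_k(y,1)$. Suppose that $k$ is large, and that this ball and its image lie in fixed compact parts of the transversals. Then $H(B_k(y,1/2))$ has Euclidean diameter at most $C2^{-k}$, where $C$ does not depend on $H$.
\end{proposition}

\begin{proof}
Put $m=T_0^\nu$. In the $k$-charts, the currents $\mu^kT_0$ range over a compact family. So Lemma \ref{Bump} gives a constant $M$ and, for each $z$, a coordinate ball $B_z\subset B_k(z,1/4)$ with a continuous function $\psi_z$ such that
$$\psi_z\leqslant1,\qquad\psi_z(z)>\tfrac34,\qquad\psi_z|_{\partial B_z}<0,\qquad dd^c\psi_z\geqslant-M\mu^kT_0.$$
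For $z\in B_k(y,1/2)$ put $O_z=B_z\cap H^{-1}(B_{H(z)})$. We claim that $\mu^{\nu k}m(O_z)\geqslant c$.

The Monge--Amp\`ere measure of a H\"older plurisubharmonic function is locally bounded by a constant times the fourth power of the Bedford--Taylor capacity \cite{DNS10}. The constant is uniform on bounded sets in the H\"older norm, as one sees by applying the result to sums $\sum2^{-i}u_i$. So in the $k$-chart at $z$, the measure $\mathbf 1_{O_z}\mu^{\nu k}m$ is at most $C(\mu^{\nu k}m(O_z))^{1/2}$ times the square of the capacity.

By Ko{\l}odziej's theorem \cite{Kol98}, this measure equals $(dd^c\varphi)^\nu$ for a continuous plurisubharmonic function $\varphi\leqslant0$ with $\|\varphi\|_\infty\lesssim(\mu^{\nu k}m(O_z))^{1/(2\nu)}$. The mixed Monge--Amp\`ere inequality \cite{Din09} gives $dd^c\varphi\wedge T_0^{\nu-1}\geqslant\mu^km$ on $O_z$. Since $H$ preserves $m$, Lemma \ref{Invariance}(2) applies on $O_z$ to
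$$w=\bigl(\psi_z+(2M+1)\varphi-1\bigr)+\psi_{H(z)}\circ H.$$
This function is negative on $\partial O_z$, so $w(z)\leqslant0$. Hence $(2M+1)\|\varphi\|_\infty\geqslant1/2$, which proves the claim.

The sets $O_z$ lie in $B_k(y,1)$, which has measure $\lesssim\mu^{-\nu k}$. They are disjoint when the points $H(z)$ are at $\gamma_k$-distance at least $1$ from each other. So $H(B_k(y,1/2))$ is covered by boundedly many unit balls of $\gamma_k$. This set is connected, and the proposition follows.
\end{proof}

\begin{corollary}\label{Equi}
For every $\eps>0$ there is $\delta>0$ with the following property. The holonomy of $\mathscr F$ along any path in a leaf of $\mathscr F$ is defined on the transverse ball of radius $\delta$ about the initial point. Its image has diameter less than $\eps$ at every stage of the path.
\end{corollary}

\begin{proof}
Fix a large $k$. Consider paths from $y$ which are finite concatenations $c_kc_{k+1}\cdots c_l$, where $c_i$ has $\gamma_i$-length less than $1$. Let $\Omega$ be the open set of their endpoints. It contains $B_k(y,1)$ and has diameter $O(2^{-k})$.

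If $z$ lies on $c_i$, then $B_{i+1}(z,1)\subset\Omega$. Suppose that $H$ is defined on $\Omega$. By Proposition \ref{Koebe} the set $H(c_i)$ has diameter $O(2^{-i})$. Summing over $i$, we see that $H(\Omega)$ has diameter at most $C2^{-k}$. For large $k$ this is so small that the next transition map along the path is defined on $H(\Omega)$. We conclude by induction on the number of charts.
\end{proof}

The maps so obtained on $\delta$-balls depend only on the homotopy class of the path in its leaf, because elementary homotopies take place in single charts. For the same reason they do not change, on a common domain, when the path is moved slightly to nearby leaves.

\section{The main results}

\begin{theorem}\label{Pi}
A simply connected compact K\"ahler manifold of positive dimension has no expansive automorphism.
\end{theorem}

\begin{proof}
Suppose that $f$ is such an automorphism. Let $x_0$ be a fixed point. Let $\pi$ be the projection of a chart of $\mathscr F$ at $x_0$ to its transversal in $\CC^\nu$, with $\pi(x_0)=0$.

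Stable leaves are dense. So there are a finite good cover $\{X_a\}$ of $X$ and continuous families of stable paths $c_a(z)$, for $z\in X_a$, from $z$ to points $e_a(z)$ of the local unstable leaf of $x_0$. The maps
$$\pi_{a,k}=\pi\circ f^{-k}\circ e_a\colon X_a\to\CC^\nu$$
are open, and tend uniformly to $0$ as $k\to\infty$.

For $z\in X_a\cap X_b$, join $e_a(z)$ to $e_b(z)$ through $z$ by these paths, and apply $f^{-k}$. Let $H_{ab,k}$ be the holonomy along the resulting path. For large $k$, Corollary \ref{Equi} shows that it is defined on a fixed ball about $0$. It is locally constant in $z$, and hence independent of $z$. On a smaller fixed ball we have
$$H_{ab,k}\circ\pi_{a,k}=\pi_{b,k},\qquad H_{bc,k}\circ H_{ab,k}=H_{ac,k},$$
the second identity holding whenever $X_a\cap X_b\cap X_c\neq\emptyset$.

Consider sequences $(G_k)$ of local homeomorphisms of $\CC^\nu$ such that $G_k(0)\to0$, and such that the maps $G_k^{\pm1}$ are defined and equicontinuous on a fixed ball about $0$ for large $k$. Identify two sequences if they agree on a fixed ball for all large $k$. These classes form a group, and $(H_{ab,k})_k$ is a cocycle with values in it.

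Since $X$ is simply connected, we can write $H_{ab}=G_b^{-1}G_a$. For large $k$ the maps $G_{a,k}\circ\pi_{a,k}$ therefore glue to a continuous open map $X\to\CC^\nu$. This is impossible, because $X$ is compact and $\nu\geqslant1$.
\end{proof}

Expansivity passes to invariant submanifolds, so Theorem \ref{Pi} can be applied to fibres of canonical fibrations.

\begin{proof}[Proof of Theorem \ref{Main}]
By Theorem \ref{Anosov}, the map $f$ is a transitive Anosov diffeomorphism. In particular its periodic points are dense.

Consider the rational quotient of $X$ \cite{Cam04}. On a dense Zariski open subset it is a proper submersion with rationally connected fibres, and $f$ permutes its very general fibres. By continuity, the fibre through a periodic point of this subset is invariant under an iterate of $f$. This fibre is simply connected \cite{Cam91}, so it is a point by Theorem \ref{Pi}. Thus $X$ is not uniruled. By Ou's theorem \cite{Ou25}, which for projective manifolds is proved in \cite{BDPP13}, the canonical bundle $K_X$ is pseudoeffective.

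We now use Tsuji's supercanonical measure \cite{Tsu11}. Consider the measures of total mass at most $1$ whose density in local coordinates is $e^\varphi$ with $\varphi$ plurisubharmonic. They exist because $K_X$ is pseudoeffective, and their densities are uniformly bounded by the mean value inequality. Their regularized upper envelope is a non-zero finite $f$-invariant measure of the same local form.

An absolutely continuous invariant measure of a transitive smooth Anosov diffeomorphism has a smooth positive density \cite{Bow75,LMM86}. So $dd^c\varphi$ is a smooth semipositive $f$-invariant form. By invariance it vanishes on the stable and on the unstable bundle. Being semipositive, it is zero. Hence $c_1(X)=0$ in $H^2(X,\RR)$.

By the Beauville--Bogomolov theorem \cite{Bea83}, $X$ has a finite \'etale cover $A\times Z$, where $A$ is a complex torus and $Z$ is simply connected. We may take it to correspond to a characteristic subgroup of $\pi_1(X)$, so that $f$ lifts. The lift is expansive, has a periodic point, and permutes the fibres of the Albanese map $A\times Z\to A$. By Theorem \ref{Pi}, $Z$ is a point. Every automorphism of $A$ is affine, and the lift is hyperbolic because it is Anosov.
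\end{proof}

\begin{remark}
The K\"ahler assumption cannot be omitted from Theorem \ref{Main}, since there are holomorphic Anosov automorphisms of nilmanifolds other than tori \cite[Example 1.5]{Can04}. Our arguments do not settle Ghys's conjecture for non-K\"ahler manifolds.
\end{remark}

\end{document}
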